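\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\bproof}{\paragraph{Proof.}}
\newcommand{\qed}{$~~\square$}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}

\begin{document}
\title{The Number of Reidemeister Moves Needed for\\ Unknotting without Extra Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A diagram of the unknot is \emph{easy} if Reidemeister moves can convert it to the trivial diagram without ever exceeding its crossing number, and \emph{hard} otherwise. We construct easy diagrams with at most $n$ crossings for which every such conversion takes at least $2^{c_1n}$ moves, where $c_1$ is a positive constant. This is optimal apart from the value of $c_1$. The same diagrams can be untangled in $O(n)$ moves if two extra crossings are allowed. We also show that deciding whether a diagram of the unknot is hard is PSPACE-complete. Both results hold in the plane and in the sphere, and extend to every knot type.
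\end{abstract}

{\em Keywords}: knot diagram, Reidemeister move, hard unknot, reconfiguration, computational complexity

\section{Introduction}

By the theorem of Alexander and Briggs \cite{AB} and Reidemeister \cite{Rei}, every diagram $\sD$ of the unknot has an \emph{untangling}, a finite sequence of Reidemeister moves ending in a diagram with no crossings. An untangling has two natural costs. One is its length. The other is its \emph{excess}, the amount by which the largest crossing number in the sequence exceeds that of $\sD$.

Hass and Lagarias \cite{HL} gave the first explicit bound for both costs. They showed that an $n$-crossing diagram of the unknot has an untangling of length $2^{O(n)}$. Building on Dynnikov's work on arc presentations \cite{Dyn}, Lackenby \cite{Lac15} reduced the length to $(236n)^{11}$, using diagrams with at most $(7n)^2$ crossings. He has recently obtained a polynomial bound for each link type \cite{Lac26}. Hass and Nowik \cite{HN} found diagrams that need quadratically many moves.

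Call $\sD$ \emph{easy} if it has an untangling of excess zero, and \emph{hard} otherwise. Hard diagrams go back to Goeritz \cite{Goe}. Burton et al.\ \cite{Bur} found diagrams in the sphere that need excess at least three, and Lunel, de Mesmay and Spreer \cite{LMS} showed that splitting a link can need unbounded excess.

The polynomial bounds on length allow many extra crossings, even when none are necessary. It is natural to ask whether an easy diagram can always be untangled quickly within its own crossing number. The analogous statement is true when crossing information is ignored, even for curves on surfaces \cite{CdM}. We show that it fails for knots as badly as it can.

\begin{theorem}\label{thm1}
There are positive constants $c_1$ and $c_2$ with the following properties.
\begin{enumerate}
\item[(i)] For all sufficiently large $n$ there is an easy diagram with at most $n$ crossings, all of whose untanglings of excess zero have at least $2^{c_1n}$ moves. This diagram has an untangling of excess two with $O(n)$ moves.
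\item[(ii)] Every easy diagram with $n\ge1$ crossings has an untangling of excess zero with at most $2^{c_2n}$ moves.
\end{enumerate}
\end{theorem}

Thus an exponential bound, of the form found in \cite{HL}, is the correct one for untanglings that use as few crossings as possible on these diagrams. The content of the theorem is in (i). Part (ii) is a counting argument, and gives $c_2=6$. We have not tried to estimate $c_1$. In the examples, exponentially many moves of type III are needed before even one crossing can be removed.

We also determine the complexity of recognizing hard diagrams.

\begin{theorem}\label{thm2}
It is PSPACE-complete to decide whether a diagram of the unknot is hard. It is also PSPACE-complete to decide whether moves of type III can convert it to a diagram from which one move removes a crossing. Both problems remain PSPACE-hard for diagrams that have an untangling of linear length and excess at most two.
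\end{theorem}

Unknottedness lies in NP \cite{HLP} and in co-NP \cite{Lac21}. In contrast, neither easiness nor hardness has polynomial certificates unless NP $=$ PSPACE. The results do not depend on the knot being trivial.

\begin{corollary}\label{cor1}
Fix any knot diagram $\sD_0$. Theorems~\ref{thm1} and~\ref{thm2} remain true, with constants depending on $\sD_0$, for diagrams of the same knot with at least as many crossings as $\sD_0$, when untanglings are replaced by sequences of moves ending in $\sD_0$.
\end{corollary}

These statements follow from a general simulation theorem. By a \emph{formula} we mean a Boolean formula in conjunctive normal form with at most three literals in each clause. A \emph{solution} is a satisfying assignment, and a \emph{walk} is a sequence of solutions in which each differs from the next in one variable. Given a formula $\varphi$, a solution $\alpha$ and a variable $t$, let $d(\varphi,\alpha,t)$ be the least number of steps in a walk from $\alpha$ to a solution in which $t$ is true. It is $\infty$ if there is no such walk. Write $|\sD|$ for the number of crossings of $\sD$.

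\begin{theorem}\label{thm3}
Given $(\varphi,\alpha,t)$, one can construct in polynomial time a diagram $\sD$ of the unknot such that, with $d=d(\varphi,\alpha,t)$:
\begin{enumerate}
\item[(i)] any sequence of type III moves from $\sD$ to a diagram that admits a crossing-reducing move has length at least $d$;
\item[(ii)] if $d<\infty$, then $\sD$ is easy;
\item[(iii)] $\sD$ has an untangling of excess at most two with $O(|\sD|)$ moves.
\end{enumerate}
If the variables are $x_1,\dots,x_N$ and the indices within each clause differ by at most $\beta$, then $|\sD|\le A_\beta N$, where $A_\beta$ depends only on $\beta$.
\end{theorem}

Formulas were encoded in diagrams by de Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} and by Koenig and Tsvietkova \cite{KT}, who proved NP-hardness results for the length of sequences of Reidemeister moves. Our encoding is different, since it must follow a long walk among solutions. The complexity of such walks was determined by Gopalan, Kolaitis, Maneva and Papadimitriou \cite{GKMP}, whose theorem we use. Representing a variable by a token that moves along a wire is in the spirit of the constraint logic of Hearn and Demaine \cite{HD}.

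We do not improve either the upper or the lower bound for the length of unrestricted untanglings. Our lower bound concerns excess zero, and we have not proved one for any positive excess.

The paper is organized as follows. In \S2 we fix conventions and outline the proof. In \S3 we show how to disable chosen edges of a diagram, and in \S4 we collect what we need about formulas. In \S5 we describe a tangle that enforces a clause, and in \S6 we assemble these tangles into a diagram. Theorem~\ref{thm3} is proved in \S7, and the remaining results in \S8.

\section{Reidemeister moves and faces}

Knot diagrams lie in the plane or the sphere and are considered up to isotopy. The crossings met in going around a face, counted with multiplicity, are its \emph{corners}, and the edges met are its \emph{sides}. We use the following description of the moves.
\begin{enumerate}
\item[(I)] A face with one corner can be removed.
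\item[(II)] A face with two distinct corners can be removed if one side passes over at both ends.
\item[(III)] A face with three distinct corners can be flipped, by sliding a side across the opposite corner, if one side passes over at both ends.
\end{enumerate}
We call (I) and (II) \emph{reducing} moves. The remaining Reidemeister moves are their inverses. A triangle in which no side passes over at both ends is \emph{cyclic}, and cannot be flipped.

In the plane the unbounded face may not be used, so every planar sequence of moves is also a spherical one. We prove lower bounds in the sphere and construct untanglings in the plane. The results then hold under both conventions.

Let $\rho(\sD)$ be the least number of type III moves, in the sphere, after which $\sD$ admits a reducing move. Put $\rho(\sD)=\infty$ if this never happens. A sequence of excess zero that lowers the crossing number must begin with type III moves followed by a reducing move. Its length therefore exceeds $\rho(\sD)$.

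We now outline the proof of Theorem~\ref{thm3}. Each variable is represented by a pair of parallel strands, one red and one blue, which cross once. This crossing, the \emph{token}, can slide along the pair, and its position gives the value of the variable. Red always passes over blue. A clause is represented by three such pairs crossing near a point. The red strands form a cyclic triangle there, and the blue strands form a cyclic triangle pointing the opposite way. This rules out exactly one of the eight ways of placing the three tokens on either side of the clause.

Small hard unknots, tied into selected edges, prevent all unwanted moves. When $t$ becomes true, some pairs of tokens can meet and cancel. This makes enough room to untie the small unknots, and the rest of the diagram then collapses.

\section{Plugs}

We use one published fact about unknots: there is a hard diagram in the sphere \cite{Bur}.

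\begin{lemma}\label{stuck}
There is a diagram $\sH$ of the unknot in the sphere with $|\sH|>0$ and $\rho(\sH)=\infty$.
\end{lemma}
\bproof
Take a hard spherical diagram $\sH$ with the fewest crossings. If type III moves and one reducing move led to a diagram $\sH'$, then $\sH'$ would be easy by minimality. So $\sH$ would be easy as well. \qed

\medskip
Let $\sH'$ be obtained from $\sH$ by type III moves, and let $p$ be an interior point of an edge of $\sH'$. Removing a small open disk about $p$ leaves a one-string tangle in a disk, which we call a \emph{half-plug}. Since $\sH'$ admits no reducing move, each of its faces has at least two corners. This applies in particular to the two faces adjacent to $p$.

A \emph{plug} consists of two half-plugs in series. Fix one plug, and call it \emph{standard}. It represents an unknotted arc. By Reidemeister's theorem for tangles, there is a constant $\kappa\geq 1$ such that the standard plug can be converted to an arc with no crossings by $\kappa$ moves inside its disk. During these moves the crossing number rises by at most $2\kappa$.

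A \emph{marked diagram} $\sE$ is a knot diagram with finitely many marked points in the interiors of its edges. A face is \emph{free} if there is no marked point on its boundary. Let $\sE^*$ be the diagram obtained by inserting a standard plug at every marked point.

\begin{lemma}\label{plug}
Suppose that at least $q$ type III moves on free faces are needed to convert $\sE$ to a marked diagram having a free face with at most two corners. Then $\rho(\sE^*)\ge q$. This includes the case $q=\infty$.
\end{lemma}
\bproof
Consider any diagram obtained from a marked diagram by inserting plugs, not necessarily standard. It has three kinds of face.

A face that comes from a non-free face of the marked diagram gains at least two corners from each half of a plug. It has at least four corners, and supports no reducing or type III move.

A face interior to a half-plug is a face of the corresponding diagram $\sH'$, with $p$ not on its boundary. It supports no reducing move. A type III move on it replaces the half-plug by another half-plug.

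The remaining faces are the free faces of the marked diagram, and moves on them leave the plugs alone.

By induction, a sequence of type III moves on $\sE^*$ induces a sequence, of no greater length, of type III moves on free faces of $\sE$. A reducing move at the end must be made on a free face. \qed

\medskip
Let $u$ be a braid diagram on $s$ strands. Its \emph{completion} is the usual planar closure of
\[
u\,u^{-1}\sigma_1\sigma_2\cdots\sigma_{s-1}.
\]
The completion is a diagram of the unknot, and can be untangled by reducing moves alone. First cancel $u$ against $u^{-1}$ by type II moves. Then remove the remaining loops by type I moves, starting with the innermost.

\begin{lemma}\label{finish}
Let $\sE$ be a completion with at least one marked point, and let $e\in\{0,2\}$. Suppose that a sequence of $q$ moves of excess at most $e$, each made in a disk containing no marked point, takes $\sE$ to a diagram with at most $|\sE|+e-2\kappa$ crossings. Then $\sE^*$ has an untangling of excess at most $e$ and length at most $2q+(\kappa+1)|\sE^*|$.
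\end{lemma}
\bproof
Make the same $q$ moves on $\sE^*$, reaching at most $|\sE^*|+e-2\kappa$ crossings. Remove the plugs one at a time. This takes at most $\kappa|\sE^*|$ moves, and the crossing number stays at most $|\sE^*|+e$.

Now reverse the $q$ moves. This returns us to $\sE$, through diagrams with at most $|\sE|+2\le|\sE^*|$ crossings. Finally untangle $\sE$ by at most $|\sE|$ reducing moves. \qed

\section{Walks among the solutions of a formula}

We may always assume that no clause is repeated and that the literals in a clause involve distinct variables. We use the following theorem of \cite{GKMP}: it is PSPACE-complete to decide whether two given solutions of a formula with at most three literals per clause are joined by a walk.

\begin{lemma}\label{pspace}
It is PSPACE-hard to decide whether $d(\varphi,\alpha,t)<\infty$.
\end{lemma}
\bproof
Let $\alpha$ and $\gamma$ be solutions of a formula. Add a new variable $t$, false in $\alpha$. Add the clause $\neg t\vee\ell$ for each literal $\ell$ that is true in $\gamma$. A walk can then make $t$ true exactly when it can reach $\gamma$. \qed

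\medskip
Exponentially long shortest walks also appear in \cite{GKMP}. We need examples whose clauses are local. The following ones work like the Chinese rings puzzle.

\begin{lemma}\label{counter}
For each $m\ge1$ there is a triple $(\varphi_m,\alpha,t)$ with $6m$ variables, numbered so that the indices in each clause differ by at most $9$, for which
\[
2^m\le d(\varphi_m,\alpha,t)<\infty .
\]
\end{lemma}
\bproof
The variables are $v_{i,j}$ with $1\le i\le m$ and $1\le j\le6$, in lexicographic order. Include the clauses $v_{i,j}\vee\neg v_{i,j+1}$ for $j\le5$. They say that the true variables of level $i$ form an initial segment. Let $p_i\in\{0,\dots,6\}$ be its length. A step of a walk changes one $p_i$ by $\pm1$.

For $i\ge2$ also include the clauses
\[
\neg v_{i,1}\vee v_{i,2}\vee v_{i-1,6},\qquad
\neg v_{i,3}\vee v_{i,4}\vee \neg v_{i-1,1},\qquad
\neg v_{i,5}\vee v_{i,6}\vee v_{i-1,6}.
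\]
These say that $p_{i-1}=6$ when $p_i$ is $1$ or $5$, and that $p_{i-1}=0$ when $p_i=3$. Let $\alpha$ make all variables false, and let $t=v_{m,6}$.

Suppose that all the $p_j$ are even. We claim that $p_i$ can be brought to any even value, changing only levels at most $i$ and leaving all the $p_j$ even at the end. This is clear for $i=1$. To change $p_i$ by $\pm2$ when $i>1$, first use induction to give $p_{i-1}$ the value required by the intermediate odd value of $p_i$. Then take two steps in level $i$. The claim shows that $d<\infty$.

Let $f_i$ be the least length of any walk along which $p_i$ goes from $0$ to $6$, or from $6$ to $0$. Along such a walk $p_i$ takes the values $1,3,5$ in this order or in the reverse order. If $i\geq 2$, then $p_{i-1}$ equals $6,0,6$ at those times. Hence $f_i\ge2f_{i-1}$. Since $f_1\ge6$, we get $d\ge f_m\ge2^m$. \qed

\medskip
Call a formula with an ordered list of clauses \emph{prepared} if
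\begin{enumerate}
\item[(a)] for each variable, all negative occurrences precede all positive occurrences;
\item[(b)] no variable occurs in two clauses that have three literals.
\end{enumerate}
A variable is \emph{live} from the first clause in which it occurs to the last, inclusive. The \emph{width} is the largest number of variables that are live at one clause.

\begin{lemma}\label{prepare}
Given $(\varphi,\alpha,t)$, where $\varphi$ has $r$ clauses, one can construct in polynomial time a triple $(\varphi',\alpha',t)$ such that:
\begin{enumerate}
\item[(i)] $\varphi'$ is prepared and has at most $4r$ clauses;
\item[(ii)] $d(\varphi',\alpha',t)\ge d(\varphi,\alpha,t)$, and either both are finite or both are infinite.
\end{enumerate}
If the indices in each clause of $\varphi$ differ by at most $\beta$, then the width of $\varphi'$ is bounded in terms of $\beta$.
\end{lemma}
\bproof
For each clause $C$ and each literal $\ell\in C$, introduce a variable $y_{C,\ell}$. Replace $C$ by the \emph{main} clause $\bigvee_{\ell\in C}y_{C,\ell}$ together with the clauses $\neg y_{C,\ell}\vee\ell$.

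List the clauses in blocks, one for each original variable $x_i$, in order of $i$. The block of $x_i$ contains first the clauses of the form $\neg y\vee\neg x_i$, then those of the form $\neg y\vee x_i$, and then the main clauses of those $C$ whose last variable is $x_i$. Conditions (a) and (b) hold.

Within this block, the only variables that can be live are $x_i$ and the $y_{C,\ell}$ for clauses $C$ whose indices lie in $[i-\beta,i+\beta]$. This bounds the width.

A solution of $\varphi'$ restricts to a solution of $\varphi$, which gives the inequality in (ii). Conversely, extend each solution of $\varphi$ by giving $y_{C,\ell}$ the value of $\ell$, and let $\alpha'$ be the extension of $\alpha$. To imitate a step that changes $x_i$, first turn off the $y_{C,\ell}$ whose literal is about to become false. This is allowed, because each such $C$ has a true literal involving another variable. Then change $x_i$, and turn on the $y_{C,\ell}$ whose literal has become true. So walks for $\varphi$ lift to walks for $\varphi'$. \qed

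\section{A tangle for a clause}

A \emph{chamber} is a tangle diagram in a rectangle whose strands are simple arcs running from the left side to the right side. Each strand divides the rectangle into a part \emph{above} it and a part \emph{below} it. These words refer to position in the plane, while \emph{over} and \emph{under} refer to crossing information.

The strands are grouped into \emph{bands}. A band consists of a red strand and a blue strand whose endpoints are adjacent on both sides of the rectangle. At every crossing of a red strand with a blue strand, the red one passes over. It follows that
\begin{equation}\label{mixed}
\mbox{a triangle with sides of both colors is never cyclic.}
\end{equation}
A crossing between the two strands of a band is a \emph{token}. A band with no token in the chamber has a \emph{sign}, which is $+$ if the red strand is above the blue one and $-$ otherwise.

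A \emph{clause chamber} contains three adjacent bands $X,Y,Z$, which enter in this order from top to bottom and leave in the reverse order. Two strands from different bands among these three cross exactly once. At crossings of equal colors, $X$ passes over $Y$, $Y$ over $Z$, and $Z$ over $X$. Any further bands in the chamber cross no strands outside themselves.

For strands $x\in X$, $y\in Y$ and $z\in Z$, put $o(x,y,z)=+$ if the crossing of $x$ and $z$ lies above $y$, and $o(x,y,z)=-$ otherwise. From now on $x,y,z$ denote the red strands and $x',y',z'$ the blue ones. The chamber has \emph{type} $\delta\in\{+,-\}$ if
\[
o(x,y,z)=\delta,\qquad o(x',y',z')=-\delta .
\]
If none of $X,Y,Z$ has a token in the chamber, their three signs form its \emph{pattern}. We call the pattern $(-\delta,\delta,-\delta)$ \emph{forbidden} for type $\delta$, and the other seven \emph{allowed}.

\begin{lemma}\label{sound}
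The type of a clause chamber is unchanged by type III moves inside it, and by adding or removing a token at an end of a band. The pattern of a clause chamber of type $\delta$ is never the forbidden one.
\end{lemma}
\bproof
The value $o(x,y,z)$ depends only on the diagram formed by these three strands. A type III move can change it only if the triangle has its sides on $x$, $y$ and $z$. Such a triangle is cyclic, so there is no such move. The same holds for the blue strands. A token at an end of a band affects neither diagram.

The second assertion does not involve crossing information. By exchanging the colors we may assume that $\delta=+$. Suppose that the pattern is $(-,+,-)$. Then $x'$ lies above $x$, $z'$ lies above $z$, and $y'$ lies below $y$. We are given that the point $x\cap z$ is above $y$.

The strand $z$ starts below $X$ and ends above it, so it meets $x$ before $x'$. It crosses $y$ once, from below to above. Therefore $x'\cap z$, which comes later on $z$, is also above $y$.

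The strand $x'$ starts above $Z$, so it meets $z'$ before $z$. It crosses $y$ once, from above to below. Therefore $x'\cap z'$, which comes earlier on $x'$, is above $y$, and hence above $y'$.

This gives $o(x',y',z')=+$, a contradiction. \qed

\medskip
We next show that there is no other obstruction. Call a clause chamber \emph{straight} if it has no tokens and, in suitable coordinates $(\xi,\eta)$, the strands $x,y,z$ lie on the lines
\[
\eta=a-\xi,\qquad \eta=b,\qquad \eta=c+\xi ,
\]
while $x',y',z'$ lie on lines of the same form with parameters $a',b',c'$. The rectangle is taken wide enough to contain all the crossings. A straight chamber has type $+$ exactly when
\begin{equation}\label{lin}
a+c-2b>0>a'+c'-2b' .
\end{equation}
Its pattern consists of the signs of $A=a-a'$, $B=b-b'$ and $C=c-c'$.

\begin{lemma}\label{live}
Every allowed pattern is realized by a straight chamber of type $\delta$. Suppose that two allowed patterns differ in one band. Take a straight chamber with the first pattern, and add a token of that band at one end. Then at most ten type III moves produce a straight chamber with the second pattern, with the token at the other end.
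\end{lemma}
\bproof
Take $\delta=+$; the other case is the same with the inequalities reversed. Given $A,B,C$, the parameters can be chosen to satisfy (\ref{lin}) if and only if
\[
A-2B+C>0 .
\]
For an allowed pattern at least one of these three terms is positive, and we may take it to be large. This proves the first assertion.

Suppose that the two patterns differ in $X$. The argument for $Y$ and $Z$ is identical. Since both patterns are allowed, one of the terms $-2B$ and $C$ is positive. So there is a solution of (\ref{lin}) with $A=0$ and with the prescribed signs of $B$ and $C$. Choose it so that no three of the five distinct lines are concurrent.

Perturb $A$ slightly, giving it the sign required by the first pattern. In the resulting straight chamber, the band $X$ is so thin that no crossing of the other four strands lies between its two strands.

The parameters that satisfy (\ref{lin}) and have the first pattern form an open convex set. Join the given chamber to the thin one by a generic line segment in this set. The diagram changes only when three lines become concurrent, and each such change is the flip of a triangle. By (\ref{lin}) this never happens for three lines of one color. So by (\ref{mixed}) each change is a type III move. There are six triples with both colors, and each becomes concurrent at most once along the segment.

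Now slide the token along the thin band. It passes each of the four other strands by one type III move, which is legal by (\ref{mixed}). The red and blue strands of $X$ have exchanged places, so we obtain a straight chamber with the second pattern. \qed

\section{A diagram for a formula}

Let $\varphi$ be a prepared formula with $r$ clauses and width $w$. Let $\alpha$ be a solution and $t$ a variable. We discard variables other than $t$ that occur in no clause. We construct a braid $u$, drawn from left to right, and mark its completion $\sE$.

\paragraph{Tracks and fences.}
Put $k=w+4$. The braid has $2k+1$ strands. Of these, $2k$ are grouped into $k$ \emph{tracks}, each consisting of two neighboring strands. The remaining strand zigzags across all the tracks, alternately downward and upward, always passing over. Each of its passes is a \emph{fence}. Between consecutive fences the tracks form a chamber, in which they are the bands.

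The edge of a fence that lies between the two strands of a track is a \emph{gate}. Each gate will be declared \emph{open} or \emph{closed}, and the gates of the first and last fences are closed. We put a marked point on every edge of $\sE$ except for
\begin{enumerate}
\item[(1)] the edges of tracks that lie between the first and last fences;
\item[(2)] the open gates.
\end{enumerate}

A \emph{wire} is the part of a track between two consecutive closed gates. The two strands of each wire are colored red and blue. A wire has a sign at every fence it meets, defined as in \S5. This sign changes each time one passes a token.

\paragraph{Stages.}
Introduce $\kappa$ new symbols $z_1,\dots,z_\kappa$, called \emph{triggers}. Append to the list of clauses two copies of $z_1\vee t$, then two copies of $z_2\vee t$, and so on. The new occurrences of $t$ are positive and come last, so condition (a) of \S4 still holds.

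The braid has one \emph{stage} for each of the $r+2\kappa$ clauses. A stage consists of the following chambers, in order:
\begin{enumerate}
\item[(1)] an \emph{idle} chamber, in which different tracks do not cross;
\item[(2)] at most $3k$ \emph{exchange} chambers, in each of which two adjacent tracks change places by means of four crossings;
\item[(3)] a clause chamber;
\item[(4)] another idle chamber.
\end{enumerate}
In an exchange chamber, the crossings of equal colors are chosen arbitrarily.

Each variable and each trigger is given a wire, running from the start of the first stage in which it occurs to the end of the last. If a clause has fewer than three literals, its stage is also given one or two \emph{blank} wires that run through this stage only. In this way exactly three wires \emph{belong} to each stage.

At most $w+4$ of these wires pass through any stage. So, working from left to right, we can put each new wire on an unoccupied track. The gates interior to these wires are open, and all other gates are closed. Unused parts of tracks have no tokens and are colored arbitrarily.

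\paragraph{Tokens and signs.}
The wire of a variable $x$ has one token. Its sign is $\epsilon(x)$ to the left of the token and $-\epsilon(x)$ to the right, where $\epsilon(x)$ is chosen below. The wire of a trigger has two tokens, with sign $+$ between them and $-$ elsewhere. A blank wire has no token.

To each of the three wires belonging to a stage we assign a \emph{bad sign}:
\[
\begin{array}{c|cccc}
\mbox{wire} & \mbox{literal } x & \mbox{literal } \neg x & \mbox{trigger} & \mbox{blank}\\ \hline
\mbox{bad sign} & -\epsilon(x) & \epsilon(x) & - & \mbox{its constant sign}
\end{array}
\]
By condition (b) of \S4, we can choose $\epsilon$ so that the three bad signs of each three-literal clause are not all equal. In the other stages we achieve the same by choosing the signs of the blank wires.

In each stage, use the exchange chambers to bring its three wires together, with the wire whose bad sign differs from the other two in the middle. Give the clause chamber the type $\delta$ equal to the bad sign of the middle wire. Then
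\begin{equation}\label{bad}
\mbox{the forbidden pattern is the one in which all three signs are bad.}
\end{equation}

\paragraph{Standard diagrams.}
Let $\gamma$ be a solution of $\varphi$. A \emph{standard diagram} for $\gamma$ is obtained as follows.
\begin{enumerate}
\item[(1)] Put the token of $x$ in the last chamber of its wire if $x$ is true, and in the first chamber if $x$ is false.
\item[(2)] Put the two tokens of each trigger in the first and last chambers of its wire.
\item[(3)] Make every clause chamber straight.
\end{enumerate}
All tokens then lie in idle chambers. The wire of a literal has its bad sign in the clause chamber exactly when the literal is false, and no trigger has its bad sign there. So all the patterns are allowed, and Lemma~\ref{live} provides the straight chambers.

We take $u$ to be the braid in a standard diagram for $\alpha$. This completes the definition of the marked diagram $\sE$. There are $O(k(r+1))$ chambers, each contributing $O(k)$ crossings. Inserting plugs multiplies the number of crossings by at most a constant, so
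\begin{equation}\label{size}
|\sE^*|=O\big((w+4)^2(r+1)\big).
\end{equation}
Only finitely many straight chambers are needed, and the construction takes polynomial time.

\section{Proof of Theorem~\ref{thm3}}

We keep the notation of \S6. A \emph{state} is a marked diagram obtained from $\sE$ by type III moves on free faces.

\begin{lemma}\label{states}
Every state has the same fences, gates and wires as $\sE$, and the same number of tokens on each wire. Its clause chambers have the same types as in $\sE$. A type III move on a free face either takes place inside a chamber or moves one token through an open gate. If a state has a free face with at most two corners, then the two tokens of some trigger lie in the same chamber.
\end{lemma}
\bproof
We argue by induction on the number of moves. We also maintain that the strands in each chamber are simple, and that two strands from different tracks cross there as often as they do in $\sE$, hence at most once.

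Consider a free face with at most three corners. Its sides are unmarked, so each is either an open gate or an edge of a track inside a chamber.

Suppose that some corner lies on a fence. One of the two sides at this corner lies on the fence, so it is an open gate. Both ends of the gate are corners, and the two neighboring sides lie on the two different strands of the wire. The face is therefore a triangle, and its third corner is a token. Flipping it moves that token through the gate and changes nothing else.

If no corner lies on a fence, the face lies inside a chamber. It cannot have one corner, since strands are simple. If it has two corners, then two strands cross twice in the chamber. These must be the two strands of a trigger. If it has three corners, its sides lie on three different strands, and flipping it preserves the number of crossings of each pair of strands.

In all cases the types of the clause chambers are preserved, by Lemma~\ref{sound}. \qed

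\medskip
For each variable $x$ choose a fence $f(x)$ that crosses the interior of its wire, with the clause chambers of all negative occurrences of $x$ on its left and those of all positive occurrences on its right. This is possible by condition (a), since the wire begins and ends with idle chambers. A state determines an assignment, in which $x$ is true if its token lies to the right of $f(x)$. The assignment of $\sE$ is $\alpha$. By Lemma~\ref{states}, one move changes the value of at most one variable.

\begin{lemma}\label{project}
The assignment of every state is a solution of $\varphi$. If the state has a free face with at most two corners, then $t$ is true in this solution.
\end{lemma}
\bproof
The sign of a wire at its first gate never changes, since that gate is closed. So in every state the signs along a wire are related to its tokens as in \S6.

Suppose that $x$ is false. The clause chamber of a positive occurrence of $x$ is then strictly to the right of the token. The wire has no token there and has sign $-\epsilon(x)$, which is bad. Similarly, if $x$ is true, its wire has no token and has the bad sign in the clause chamber of each negative occurrence. Blank wires always have their bad sign. An unsatisfied clause would therefore give the forbidden pattern, by (\ref{bad}). This contradicts Lemma~\ref{sound}.

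If there is a free face with at most two corners, then the two tokens of some trigger lie in one chamber. Two clause chambers have this trigger as one of their three wires, and at least one of them contains neither token. In that chamber the trigger has sign $-$, which is bad. The blank wire there is also bad. So the wire of $t$ cannot be free of tokens and bad there. By the previous paragraph, $t$ is true. \qed

\medskip
In the other direction, a token can be pushed along its wire by moves that avoid the marked points, provided that no other token is in the way and that the exchange and clause chambers it meets contain no tokens. It passes an open gate by one type III move, since the fence passes over both strands. It passes an exchange by two moves, by (\ref{mixed}). By Lemma~\ref{live}, it passes a straight clause chamber in at most ten moves and leaves it straight, whenever the patterns before and after are both allowed.

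\begin{lemma}\label{lift}
If $d(\varphi,\alpha,t)<\infty$, then $\sE^*$ is easy. In every case $\sE^*$ has an untangling of excess at most two and length $O(|\sE^*|)$.
\end{lemma}
\bproof
Let $\gamma$ and $\gamma'$ be solutions that differ only in $x$. In a standard diagram for $\gamma$, push the token of $x$ from one end of its wire to the other. In each clause chamber that involves $x$, the pattern changes from that of $\gamma$ to that of $\gamma'$, and both are allowed. We arrive at a standard diagram for $\gamma'$.

If $d<\infty$, we can therefore reach by type III moves a standard diagram in which $t$ is true. In all the trigger stages the wire of $t$ now has the sign that is not bad, so either sign of the trigger is allowed. Push the left token of each trigger to the last chamber of its wire. There it bounds a two-cornered face with the right token. Red passes over blue at both corners, so a type II move removes the pair. This removes $2\kappa$ crossings in all, and Lemma~\ref{finish} applies with $e=0$.

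For the second assertion we start again from $\sE$. If $t$ is true in $\alpha$, we cancel the triggers at once. Otherwise, use one increasing type II move to create two new tokens in the last chamber of the wire of $t$, with red over blue. Push the left one leftward through all the trigger stages. This is possible because no trigger has its bad sign in a clause chamber.

The wire of $t$ now has sign $\epsilon(t)$ in the clause chambers of these stages, so the triggers can be cancelled as before. The number of moves made is at most a constant times the number of chambers. We have reached $|\sE|+2-2\kappa$ crossings with excess two, and Lemma~\ref{finish} applies with $e=2$. \qed

\paragraph{Proof of Theorem~\ref{thm3}.}
Replace the given triple by the prepared one of Lemma~\ref{prepare}. Construct $\sE$ from it and put $\sD=\sE^*$. This is a diagram of the unknot.

By Lemmas~\ref{states} and~\ref{project}, a sequence of states that ends with a free face having at most two corners gives a walk, of no greater length, that ends with $t$ true. Lemma~\ref{plug} and Lemma~\ref{prepare} then give $\rho(\sD)\ge d$, which is (i). Parts (ii) and (iii) follow from Lemmas~\ref{prepare} and~\ref{lift}.

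If the indices in each clause differ by at most $\beta$, then the number of clauses is at most $N$ times a function of $\beta$, and the width of the prepared formula is bounded in terms of $\beta$. The bound on $|\sD|$ follows from (\ref{size}). \qed

\section{Proofs of Theorems~\ref{thm1} and~\ref{thm2}}

\paragraph{Proof of Theorem~\ref{thm1}.}
Apply Theorem~\ref{thm3} to the formula $\varphi_m$ of Lemma~\ref{counter}. We obtain an easy diagram $\sD_m$ with
\[
|\sD_m|\le 6A_9m,\qquad \rho(\sD_m)\ge2^m .
\]
As observed in \S2, every untangling of $\sD_m$ of excess zero has more than $\rho(\sD_m)$ moves. Taking $m=\lfloor n/(6A_9)\rfloor$ proves the lower bound in (i), with $c_1=1/(12A_9)$. The short untangling is given by Theorem~\ref{thm3}(iii).

For (ii), Tutte \cite{Tut} showed that the number of rooted 4-valent planar maps with $j$ vertices is
\[
\frac{2\cdot3^j\,(2j)!}{j!\,(j+2)!}\le12^j .
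\]
So there are at most $24^j$ knot diagrams with $j$ crossings, in the plane or in the sphere. There are at most $2\cdot24^n\le2^{6n}$ diagrams with at most $n$ crossings. A shortest untangling of excess zero visits each of them at most once. \qed

\paragraph{Proof of Theorem~\ref{thm2}.}
A diagram with at most $n$ crossings can be stored in polynomial space, and a Reidemeister move on it can be made in polynomial time. Guessing the moves one at a time shows that easiness, and the condition $\rho<\infty$, can be tested in nondeterministic polynomial space. By Savitch's theorem \cite{Sav} both problems, and their complements, lie in PSPACE. The same argument applies in the plane.

Let $\sD$ be the diagram of Theorem~\ref{thm3}. If $d=\infty$, then $\rho(\sD)=\infty$ and $\sD$ is hard. If $d<\infty$, then $\sD$ is easy, and so type III moves lead to a diagram with a reducing move. Both problems are therefore PSPACE-hard by Lemma~\ref{pspace}. The last assertion follows from Theorem~\ref{thm3}(iii). \qed

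\paragraph{Proof of Corollary~\ref{cor1}.}
In \S6, take the connected sum of $\sE$ with $\sD_0$ along the outermost closing arc, and mark all the new edges. There are no new free faces, so the lower bounds of \S7 are unchanged. They apply to sequences of excess zero ending in $\sD_0$, because such sequences lower the crossing number. The final reducing moves in the proof of Lemma~\ref{finish} now end in $\sD_0$. The counting argument and the polynomial space algorithms are the same as before. \qed

\paragraph{Remarks.}
(1) The width of the prepared version of $\varphi_m$ does not depend on $m$. So the diagrams in Theorem~\ref{thm1} are, apart from their plugs, closed braids on a fixed number of strands.

(2) Our untanglings of excess zero use increasing moves to remove the plugs, after the crossing number has dropped. The lower bound applies in particular to sequences with no increasing moves, but our examples are not claimed to have untanglings of that kind.

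(3) Two extra crossings defeat the construction, because they can create a false pair of tokens. We do not know whether, for every fixed $e$, there are easy diagrams all of whose untanglings of excess at most $e$ are exponentially long.

\end{document}
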